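\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\eps{{\varepsilon}}
\def\vx{{\bf x}}
\def\vy{{\bf y}}
\def\vz{{\bf z}}

\begin{document}

\title[On Wirsing's conjecture for complex and $p$-adic numbers]
{On Wirsing's conjecture for complex numbers in degree four, and its $p$-adic analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a non-real transcendental number. For an integer $n\ge 2$, let
$w_n^*(\xi)$ be Koksma's exponent of approximation to $\xi$ by algebraic numbers
of degree at most $n$. The complex form of Wirsing's conjecture predicts that
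$w_n^*(\xi)\ge (n-1)/2$, which is elementary for $n\le 3$. We prove the conjecture
for $n=4$, in its strong form: there are a constant $c$ and infinitely many
algebraic numbers $\alpha$ of degree at most four with
$|\xi-\alpha|\le c\,H(\alpha)^{-5/2}$. More generally, we obtain the optimal
exponent in degree $2d$ for numbers of degree $d$ over $\R$ or $\Q_p$.
We also improve the known lower bounds in large degree for complex and $p$-adic numbers.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $v$ is either the symbol $\infty$ or a prime number $p$, and
$\Q_\infty=\R$. We write $|\cdot|$ for the extension of the usual absolute value of
$\Q_v$ to an algebraic closure $\overline{\Q}_v$. This paper deals with the
approximation to an element $\xi$ of $\overline{\Q}_v$ by algebraic numbers of
bounded degree. We call
$$
d=[\Q_v(\xi):\Q_v]
$$
the \emph{local degree} of $\xi$. It is $1$ for a real number and $2$ for a non-real
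complex number. Otherwise, the words `algebraic', `transcendental' and `degree'
refer to the field $\Q$. The height $H(\alpha)$ of an algebraic number $\alpha$ is the
largest ordinary absolute value of the coefficients of its minimal polynomial over $\Z$.

\begin{definition}
Let $n\ge 1$ be an integer and $\xi$ an element of $\overline{\Q}_v$. The exponent
$w_n^*(\xi)$ is the supremum of the real numbers $w$ for which
$$
0<|\xi-\alpha|\le H(\alpha)^{-w-1}
$$
holds for infinitely many algebraic numbers $\alpha$ in $\Q_v(\xi)$ of degree at most $n$.
\end{definition}

In 1961, Wirsing \cite{Wi61} asked whether $w_n^*(\xi)\ge n$ for every real
transcendental number $\xi$. Schmidt \cite{Sch80} later conjectured that the exponent
is even attained, up to a multiplicative constant. For a non-real transcendental
number the corresponding conjecture is
\begin{equation}\label{conjC}
w_n^*(\xi)\ge \frac{n-1}{2},\qquad n\ge 2.
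\end{equation}
In both cases the proposed bound is the value of $w_n^*$ at almost every point, by the
work of Sprind\v zuk \cite{Sp69}; see also \cite{Bu04}. These two statements and their
$p$-adic analogues are summarized by
\begin{equation}\label{conj}
w_n^*(\xi)\ge \frac{n+1}{d}-1,\qquad n\ge d.
\end{equation}

The box principle provides integer polynomials $P$ of degree at most $n$ that are small
enough at $\xi$ to give \eqref{conj}, unless $P'(\xi)$ is small as well. This cannot
happen when $n<2d$, since no non-zero polynomial over $\Q_v$ of degree less than $2d$ has
a double root at $\xi$. The first non-trivial case of \eqref{conj} is therefore $n=2d$.

For real numbers, this case was settled in 1967 by Davenport and Schmidt \cite{DaSc67}.
Wirsing's general bound $(n+1)/2$ has since been raised to $n/\sqrt3$, for $n\ge4$, by
Badziahin and Schleischitz \cite{BaSc21}, and to $n/(2-\log 2)$ by Po\"els \cite{Po25}.
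Elements of $\Q_p$ were studied by Morrison \cite{Mo78} and Teuli\'e \cite{Te02}, and
Dixit \cite{Di26} has recently obtained for them the bound $n/(2-\log 2)-1$.

Less is known when $d\ge 2$. Wirsing \cite{Wi61} proved that $w_n^*(\xi)\ge n/4$ for
non-real transcendental $\xi$. For the later refinements, due to Tsishchanka, we refer to
\cite[Chapter 9]{Bu04} and \cite{Ts}. As far as we know, they all have the form
$n/4+O(1)$, and \eqref{conjC} has remained open for every $n\ge 4$. Non-real
\emph{algebraic} numbers were treated by Bugeaud and Evertse \cite{BuEv09} by means of the
Subspace Theorem.

Our main purpose is to prove \eqref{conjC} for $n=4$ and, more generally, \eqref{conj} for
$n=2d$. We do not settle the conjecture for any $n>2d$. In that range we
extend the method of Po\"els to numbers of arbitrary local degree.

The ordinary absolute value on $\Q$ is written $|\cdot|_\infty$ when it has to be
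distinguished from $|\cdot|$. For a vector $\vx$, or a polynomial identified with its
vector of coefficients, $\|\vx\|$ and $\|\vx\|_\infty$ are the maximum norms attached to
$|\cdot|$ and $|\cdot|_\infty$. If $\vx$ is rational and non-zero, then
$H(\vx)=\|\vx_0\|_\infty$, where $\vx_0$ is a primitive integer vector proportional to $\vx$.
We write $a\ll b$ if $a$ is at most a constant times $b$, and $a\asymp b$ if $a\ll b\ll a$.
The dependence of the constants is specified in each section.

\section{Main results}

We begin with the complex case.

\begin{theorem}\label{ThC}
Let $\xi$ be a non-real complex number which is not algebraic of degree at most $4$.
There exist a positive constant $c=c(\xi)$ and infinitely many algebraic numbers
$\alpha$ of degree at most $4$ such that
$$
|\xi-\alpha|\le c\,H(\alpha)^{-5/2}.
$$
In particular, we have $w_4^*(\xi)\ge 3/2$.
\end{theorem}

Theorem \ref{ThC} is the case $v=\infty$, $d=2$, $n=4$ of the next statement, whose
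last assertion shows that the exponent is best possible.

\begin{theorem}\label{ThLocal}
Let $\xi$ in $\overline{\Q}_v$ have local degree $d$, and let $n$ be an integer with
$d\le n\le 2d$. Assume that $\xi$ is not algebraic of degree at most $n$. Then there exist a
positive constant $c=c(v,n,\xi)$ and infinitely many algebraic numbers $\alpha$ in
$\Q_v(\xi)$ of degree at most $n$ such that
\begin{equation}\label{main}
|\xi-\alpha|\le c\,H(\alpha)^{-(n+1)/d}.
\end{equation}
If $\xi$ is algebraic of degree $n+1$, then \eqref{main} has no solution of degree at most
$n$ when $c$ is sufficiently small.
\end{theorem}

What is new in Theorem \ref{ThLocal} is the case $n=2d$ with $d\ge 2$. The case $d=1$,
$n=2$ consists of the theorem of Davenport and Schmidt and its $p$-adic counterpart, for
which we claim no priority; see \cite{DaSc67,Mo78,Te02}. The last assertion is
Liouville's inequality.

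We derive Theorem \ref{ThLocal} from a result on systems of linear forms.

\begin{theorem}\label{ThForms}
Let $d,e,N$ be positive integers with $N>2d$. Let $L\colon\Q_v^N\to\Q_v^d$ and
$M\colon\Q_v^N\to\Q_v^e$ be linear maps such that
$$
\dim(\ker L\cap\ker M)\le 1\qquad\hbox{and}\qquad \ker L\cap\Q^N=\{0\}.
$$
Then there exist a positive constant $c$ and infinitely many primitive vectors $\vx$ in
$\Z^N$ with
\begin{equation}\label{forms}
\|L(\vx)\|\le c\,\|M(\vx)\|\,H(\vx)^{-N/d}.
\end{equation}
\end{theorem}

For $v=\infty$ and $d=1$, this is a theorem of Davenport and Schmidt \cite{DaSc68}. As in
\cite{DaSc67}, we start from the remark that, if the conclusion fails, then all good
approximations are nearly parallel, and we look for a shorter vector in the plane spanned by
two of them. However, we use neither the sequence of minimal points nor $N\times N$
determinants. Instead, a second application of Dirichlet's theorem, inside that plane, leads
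to an infinite descent.

Our last result holds in every degree.

\begin{theorem}\label{ThAll}
Let $\xi$ in $\overline{\Q}_v$ be transcendental, of local degree $d$. For every integer
$n\ge d$, we have
$$
w_n^*(\xi)\ge\frac{n+1}{d\,(2-\log 2)}-1.
$$
\end{theorem}

For non-real complex numbers, this replaces Wirsing's coefficient $1/4$ by $0.382\ldots$
For $\xi$ in $\Q_p$, it exceeds the bound of \cite{Di26} by $0.765\ldots$ For real $\xi$, it is
slightly weaker than the theorem of Po\"els \cite{Po25}. The method of proof is his, although
we treat the final optimization problem differently.

\section{Proof of Theorem \ref{ThForms}}

In this section, the implied constants depend at most on $v$, $L$ and $M$, unless stated
otherwise. Until the end of the proof of Lemma \ref{LemDir}, we only assume that $N>d$ and
$\ker L\cap\Q^N=\{0\}$. Set $\nu=N/d$. For a non-zero vector $\vx$ in $\Q^N$, define
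$$
\ell(\vx)=\frac{\|L(\vx)\|}{\|\vx\|},\qquad
m(\vx)=\frac{\max\{\|L(\vx)\|,\|M(\vx)\|\}}{\|\vx\|},\qquad
\psi(\vx)=\ell(\vx)\,H(\vx)^{\nu}.
$$
These numbers are positive. Like $H(\vx)$, they depend only on the class of $\vx$ in
${\mathbb P}^{N-1}(\Q)$, and we call such a class a \emph{point}. There are only finitely many
points of bounded height. Hence, along any sequence of points,
\begin{equation}\label{north}
\hbox{$\ell(\vx)\to0$ implies $H(\vx)\to\infty$.}
\end{equation}

In order to treat all places at once, we set
$$
\cO=\Z\quad\hbox{if $v=\infty$},\qquad
\cO=\{a\in\Z[1/p]: |a|_\infty\le1\}\quad\hbox{if $v=p$}.
$$
In both cases, every non-zero $a$ in $\cO$ satisfies $|a|\ge 1$. We first collect some
standard facts.

\begin{lemma}\label{LemDir}
The following assertions hold.
\begin{enumerate}
\item[(i)] If $\vx$ in $\cO^N$ is non-zero, then $H(\vx)\le\|\vx\|$. If $\vz=a\vx-b\vy$ is
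non-zero, with $a,b$ in $\cO$ and $\vx,\vy$ in $\cO^N$, then $H(\vz)\le2\|\vz\|$.
\item[(ii)] Every point has a representative $\vy$ in $\cO^N$ with $\|\vy\|\asymp H(\vy)$.
\item[(iii)] There is a constant $C_0$ such that, for every $T\ge1$, some non-zero $\vx$ in
$\cO^N$ satisfies
$$
\|\vx\|\le T,\qquad \ell(\vx)\le\|L(\vx)\|\le C_0T^{1-\nu},\qquad\psi(\vx)\le C_0 .
$$
In particular, $\psi(\vx)\le C_0$ for infinitely many points $\vx$.
\item[(iv)] For every $T\ge1$ and every $\theta$ in $\Q_v$ with $|\theta|\le1$, there are $a,b$ in
$\cO$ with $1\le|a|\le T$ and $|a\theta-b|\ll T^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v=\infty$, assertions (i) and (ii) are clear. Let $v=p$. If $\vz$ in $\Z[1/p]^N$ is
non-zero, then its product with the rational number $\|\vz\|$ lies in $\Z^N$. Hence
\begin{equation}\label{prod}
H(\vz)\le\|\vz\|\,\|\vz\|_\infty,
\end{equation}
and (i) follows. For (ii), divide a primitive integer representative by the least power of $p$
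which is not smaller than its height.

Set $U=\lfloor T\rfloor$ if $v=\infty$, and let $U$ be the largest power of $p$ not exceeding $T$
if $v=p$. Apply the box principle to the images under $L$ of the elements of
$\{0,\ldots,U\}^N$. We get a non-zero $\vx_0$ in $\Z^N$ with $\|\vx_0\|_\infty\le U$ and
$$
\|L(\vx_0)\|\ll U^{1-\nu}\quad\hbox{if $v=\infty$},\qquad
\|L(\vx_0)\|\ll U^{-\nu}\quad\hbox{if $v=p$}.
$$
Take $\vx=\vx_0$ in the first case and $\vx=\vx_0/U$ in the second. Then $\vx$ lies in $\cO^N$,
$\|\vx\|\le T$ and $\|L(\vx)\|\le C_0T^{1-\nu}$ for a suitable $C_0$. The bounds for $\ell(\vx)$
and $\psi(\vx)$ follow from $1\le H(\vx)\le\|\vx\|\le T$. The last claim of (iii) then follows
from \eqref{north}.

For $v=\infty$, assertion (iv) is Dirichlet's theorem. Let $v=p$. If $U=1$, take $a=1$ and $b=0$.
Otherwise, the box principle gives integers $a_0,b_0$ in $[-U,U]$, not both zero, with
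$|a_0\theta-b_0|\le U^{-2}$. Here $a_0\ne0$, since $U^2>U$. The numbers $a=a_0/U$ and
$b=b_0/U$ have the required properties.
\end{proof}

From now on, all the assumptions of Theorem \ref{ThForms} are in force. In particular,
$\nu>2$. We write $\vx\wedge\vy$ for the vector of the minors $x_iy_j-x_jy_i$.

\begin{lemma}\label{LemWedge}
All non-zero vectors $\vx,\vy$ in $\Q^N$ satisfy
$$
\|\vx\wedge\vy\|\ll\|\vx\|\,\|\vy\|\,\bigl(m(\vx)+m(\vy)\bigr).
$$
\end{lemma}

\begin{proof}
Let $E=\ker L\cap\ker M$ and fix a complement $F$ of $E$ in $\Q_v^N$. Write
$\vx=\vx_E+\vx_F$ and $\vy=\vy_E+\vy_F$ accordingly. The map $(L,M)$ is injective on $F$, thus
$\|\vx_F\|\ll m(\vx)\|\vx\|$ and $\|\vy_F\|\ll m(\vy)\|\vy\|$. Also $\|\vx_E\|\ll\|\vx\|$.
Since $\dim E\le1$, we have $\vx_E\wedge\vy_E=0$. Therefore
$\vx\wedge\vy=\vx_F\wedge\vy+\vx_E\wedge\vy_F$, and the lemma follows.
\end{proof}

The next proposition is the main step. It produces a third approximation from two given ones.

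\begin{proposition}\label{PropStep}
Let $C$ be a positive real number. Let $\vx,\vy$ in $\cO^N$ be linearly independent, and set
$Y=\|\vy\|$ and $\tau=\|\vx\wedge\vy\|/Y^2$. Assume that
$$
\|\vx\|\le Y,\qquad \max\{\|L(\vx)\|,\|L(\vy)\|\}\le CY^{1-\nu},\qquad\tau\le1 .
$$
Then there is a point $\vz$ such that
\begin{equation}\label{step}
H(\vz)\ll\tau^{1/2}Y,\qquad\ell(\vz)\ll Y^{2-\nu},\qquad\psi(\vz)\ll m(\vy)+m(\vz),
\end{equation}
where the implied constants may also depend on $C$.
\end{proposition}

\begin{proof}
Choose an index $i$ with $|y_i|=Y$ and set $\theta=x_i/y_i$. Then $|\theta|\le1$. The coordinates
of $\vx-\theta\vy$ are the numbers $(x_jy_i-x_iy_j)/y_i$, thus
$$
\|\vx-\theta\vy\|\le\tau Y .
$$
By Lemma \ref{LemDir} (iv) with $T=\tau^{-1/2}$, there are $a,b$ in $\cO$ such that
$$
1\le|a|\le\tau^{-1/2},\qquad|a\theta-b|\ll\tau^{1/2}.
$$
Note that $|b|\ll|a|$. The vector
$$
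\vz=a\vx-b\vy=a(\vx-\theta\vy)+(a\theta-b)\vy
$$
is non-zero and satisfies
\begin{equation}\label{zsize}
1\le H(\vz)\le2\|\vz\|\ll\tau^{1/2}Y,\qquad\|L(\vz)\|\ll|a|\,Y^{1-\nu}.
\end{equation}
This contains the first estimate in \eqref{step}. It also shows that
$|a|\le\tau^{-1/2}\ll Y$, whence
$$
\ell(\vz)\le2\|L(\vz)\|\ll Y^{2-\nu}.
$$

Since $\vz\wedge\vy=a\,\vx\wedge\vy$, Lemma \ref{LemWedge} gives
\begin{equation}\label{abound}
|a|\,\tau Y^2=\|\vz\wedge\vy\|\ll\|\vz\|\,Y\,\bigl(m(\vy)+m(\vz)\bigr).
\end{equation}
Using \eqref{zsize}, then \eqref{abound}, and then \eqref{zsize} again, we obtain
\begin{align*}
\psi(\vz)&\ll\|L(\vz)\|\,\|\vz\|^{\nu-1}\ll|a|\Bigl(\frac{\|\vz\|}{Y}\Bigr)^{\nu-1}\\
&\ll\frac1\tau\Bigl(\frac{\|\vz\|}{Y}\Bigr)^{\nu}\bigl(m(\vy)+m(\vz)\bigr)
\ll\tau^{\nu/2-1}\bigl(m(\vy)+m(\vz)\bigr).
\end{align*}
As $\tau\le1$ and $\nu>2$, the last estimate in \eqref{step} follows.
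\end{proof}

\begin{proof}[Proof of Theorem \ref{ThForms}]
Let $c$ be a large real number. The implied constants below do not depend on $c$. Assume that
\eqref{forms} has only finitely many primitive solutions. Then there is $H_0$, which we take
larger than $c^{1/\nu}$, such that
\begin{equation}\label{hyp}
m(\vx)\le\psi(\vx)/c\qquad\hbox{for every point $\vx$ with $H(\vx)\ge H_0$.}
\end{equation}
We claim that, if $c$ is large enough, then to every point $\vy$ of sufficiently large height
with $\psi(\vy)\le2C_0$ we can attach a point $\vz$ such that
\begin{equation}\label{descent}
H(\vz)<H(\vy),\qquad\psi(\vz)\le\psi(\vy)/2,
\end{equation}
and such that $H(\vz)$ tends to infinity with $H(\vy)$.

Represent $\vy$ as in Lemma \ref{LemDir} (ii) and set $Y=\|\vy\|$. Then
$$
\|L(\vy)\|=\psi(\vy)\,Y\,H(\vy)^{-\nu}\ll Y^{1-\nu}.
$$
Lemma \ref{LemDir} (iii) with $T=H(\vy)/2$ provides a non-zero $\vx$ in $\cO^N$ with
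$$
H(\vx)\le\|\vx\|<H(\vy)\le Y,\qquad\ell(\vx)\le\|L(\vx)\|\ll Y^{1-\nu},\qquad\psi(\vx)\le C_0 .
$$
The vectors $\vx$ and $\vy$ have different heights, so they are linearly independent. By
\eqref{north}, both heights exceed $H_0$ when $Y$ is large. Lemma \ref{LemWedge} and \eqref{hyp}
then yield
$$
\tau:=\|\vx\wedge\vy\|/Y^2\ll m(\vx)+m(\vy)\ll1/c .
$$
Thus $\tau\le1$ if $c$ is large enough, and Proposition \ref{PropStep} gives a point $\vz$
satisfying \eqref{step}.

By the first estimate in \eqref{step}, we have $H(\vz)\ll c^{-1/2}H(\vy)$, hence $H(\vz)<H(\vy)$
if $c$ is large enough. Since $\nu>2$, the second estimate and \eqref{north} show that $H(\vz)$
tends to infinity with $Y$. In particular, \eqref{hyp} applies to $\vz$ when $Y$ is large. The
third estimate now gives
$$
\psi(\vz)\ll\bigl(\psi(\vy)+\psi(\vz)\bigr)/c .
$$
If $c$ is large enough, then $\psi(\vz)\le(\psi(\vy)+\psi(\vz))/3$, that is,
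$\psi(\vz)\le\psi(\vy)/2$. This proves the claim.

Let $\kappa$ be the lower limit of $\psi(\vx)$ as the height of the point $\vx$ tends to infinity.
We have $\kappa\le C_0$ by Lemma \ref{LemDir} (iii). Applying the claim along a sequence of points
that realizes $\kappa$, we get $\kappa\le\kappa/2$. Thus $\kappa=0$. Consequently, for every
$\eps$ in $(0,C_0)$, we can choose a point $\vy$ of least height among those with
$\psi(\vy)\le\eps$. Since $\psi$ is positive, the height of $\vy$ tends to infinity as $\eps$
tends to $0$. For small $\eps$ the claim applies to $\vy$, and \eqref{descent} contradicts the
minimality of $H(\vy)$.
\end{proof}

\section{Proofs of Theorems \ref{ThC} and \ref{ThLocal}}

In this section and the next, we write $K=\Q_v(\xi)$ and $N=n+1$, and the implied constants
depend at most on $v$, $n$ and $\xi$. By Gelfond's Lemma \cite[Lemma A.3]{Bu04} and Gauss's Lemma,
non-zero rational polynomials $P,Q$ of degree at most $n$ satisfy
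\begin{equation}\label{gelfond}
H(PQ)\asymp H(P)H(Q),\qquad\|PQ\|\asymp\|P\|\,\|Q\| .
\end{equation}
In particular, every root $\alpha$ of $P$ satisfies $H(\alpha)\ll H(P)$.

We identify $\Q_v^N$ with the space of polynomials of degree at most $n$ over $\Q_v$. By choosing
a basis, we also identify $K$ with $\Q_v^d$. The absolute value of $K$ is then equivalent to the
maximum norm. Consider the linear maps
$$
L(P)=P(\xi),\qquad M(P)=P'(\xi).
$$
Let $f$ be the minimal polynomial of $\xi$ over $\Q_v$. The common kernel of $L$ and $M$ consists
of the multiples of $f^2$. It is trivial if $n<2d$ and has dimension one if $n=2d$.

\begin{proof}[Proof of Theorem \ref{ThLocal}]
By assumption, $L$ vanishes at no non-zero rational polynomial. We first check that infinitely many
primitive integer polynomials $P$ of degree at most $n$ satisfy
\begin{equation}\label{PP}
0<|P(\xi)|\ll|P'(\xi)|\,H(P)^{-N/d}.
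\end{equation}
For $n=2d$, this is Theorem \ref{ThForms}. For $d\le n<2d$, Lemma \ref{LemDir} (iii) gives
infinitely many $P$ with $|P(\xi)|\ll\|P\|\,H(P)^{-N/d}$. As $(L,M)$ is injective, those of large
height satisfy $|P'(\xi)|\gg\|P\|$, and \eqref{PP} follows.

Let $P$ be as in \eqref{PP} and let $\alpha$ be a root of $P$ in $\overline{\Q}_v$ nearest to $\xi$.
The quotient $P'(\xi)/P(\xi)$ is the sum of the numbers $1/(\xi-\beta)$ over the roots $\beta$ of
$P$, counted with multiplicity. Hence
\begin{equation}\label{delta}
0<\delta:=|\xi-\alpha|\le n\,\frac{|P(\xi)|}{|P'(\xi)|}\ll H(P)^{-N/d}\ll H(\alpha)^{-N/d}.
\end{equation}
As $H(P)$ tends to infinity, $\delta$ tends to $0$, so $H(\alpha)$ tends to infinity. We thus obtain
infinitely many solutions of \eqref{main}. When $K=\C$ there is nothing more to verify, and
Theorem \ref{ThC} is proved.

In general, we must show that $\alpha$ lies in $K$ when $H(P)$ is large. Assume that it does not.
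Then $\alpha$ has a conjugate $\alpha'\neq\alpha$ over $K$, and $|\xi-\alpha'|=\delta$. Let
$\sigma_1,\ldots,\sigma_d$ be automorphisms of $\overline{\Q}_v$ over $\Q_v$ which send $\xi$ to the
$d$ roots of $f$. They are isometries. For small $\delta$, the $2d$ numbers
$\sigma_j(\alpha),\sigma_j(\alpha')$ are therefore distinct and bounded. They are roots of the
minimal polynomial $A$ of $\alpha$ over $\Z$. Thus $A$ has degree $n=2d$ and has no other root. Its
discriminant $D$ is a non-zero integer with
$$
|D|\ll\|A\|^{4d-2}\,\delta^{2d},\qquad|D|_\infty\ll H(\alpha)^{4d-2}.
$$
If $v=\infty$, then $|D|\ge1$ and $\|A\|=H(\alpha)$. If $v=p$, then $|D|\ge1/|D|_\infty$ and
$\|A\|=1$. In both cases we get $\delta\gg H(\alpha)^{-2+1/d}$. Since $N/d=2+1/d$, this contradicts
\eqref{delta} when $H(\alpha)$ is large.

Finally, assume that $\xi$ is algebraic of degree $N$, with conjugates $\xi_1,\ldots,\xi_N$ in
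$\overline{\Q}_v$. Let $\alpha$ have degree at most $n$ and minimal polynomial $A$ over $\Z$, and
suppose that $\delta=|\xi-\alpha|\le1$. Then $|A(\xi_i)|\ll\|A\|\delta$ for the $d$ roots $\xi_i$ of
$f$, and $|A(\xi_i)|\ll\|A\|$ for the others. The product $R=A(\xi_1)\cdots A(\xi_N)$ is a non-zero
rational number with bounded denominator, and
$$
|R|\ll\|A\|^{N}\delta^{d},\qquad|R|_\infty\ll H(\alpha)^{N}.
$$
Distinguishing the same two cases, we get $\delta\gg H(\alpha)^{-N/d}$. This is the last assertion
of the theorem.
\end{proof}

\section{Proof of Theorem \ref{ThAll}}

In view of Theorem \ref{ThLocal}, we assume that $n>2d$, so that $N\ge 4$. For a non-zero rational
polynomial $P$ and a real number $q\ge0$, we now set
$$
\ell(P)=\frac{|P(\xi)|}{\|P\|},\qquad m(P)=\frac{\max\{|P(\xi)|,|P'(\xi)|\}}{\|P\|},
$$
and
$$
H_q(P)=H(P)\max\{1,e^q\ell(P)\}.
$$
For $1\le k\le N$, let $\lambda_k(q)$ be the least number $\lambda$ such that there are $k$ linearly
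independent rational polynomials $P$ of degree at most $n$ with $H_q(P)\le\lambda$. We have
$\lambda_1(0)=1$ and $\lambda_1(q)\le\lambda_1(q')\le e^{q'-q}\lambda_1(q)$ for $q'\ge q$. Thus
$\lambda_1$ is continuous. It tends to infinity because $\xi$ is transcendental.

We need three auxiliary results.

\begin{lemma}\label{LemMink}
For every $q\ge0$, we have $\lambda_1(q)\cdots\lambda_N(q)\ll e^{dq}$.
\end{lemma}

\begin{proof}
Let $v=\infty$. Every non-zero integer polynomial $P$ satisfies
$H_q(P)\le\max\{\|P\|,e^q|P(\xi)|\}$. The right-hand side is a norm on $\R^N$ whose unit ball has
volume $\gg e^{-dq}$. Now let $v=p$. The integer polynomials $P$ with $|P(\xi)|\le e^{-q}$ form a
sublattice of $\Z^N$ of index $\ll e^{dq}$. By \eqref{prod}, its non-zero elements satisfy
$H_q(P)\le\|P\|_\infty$. In both cases, we conclude by Minkowski's second theorem.
\end{proof}

\begin{lemma}\label{LemNewton}
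There is a constant $c_1>0$ with the following property. Every non-zero rational polynomial $P$ of
degree at most $2n$ with $\ell(P)\le c_1m(P)^2$ has a root $\alpha$ in $K$ such that
$|\xi-\alpha|\le2\ell(P)/m(P)$.
\end{lemma}

\begin{proof}
We may assume that $\|P\|=1$. Then $m(P)\ll1$. If $c_1$ is small, it follows that $m(P)=|P'(\xi)|$
and that $\rho:=2\ell(P)/m(P)\le1$. Write $P(\xi+t)=P(\xi)+P'(\xi)t+G(t)$. On the disc $|t|\le\rho$
of $K$ we have $|G(t)-G(t')|\ll\rho|t-t'|$, and $\rho\le 2c_1|P'(\xi)|$. Hence, for small $c_1$, the
map $t\mapsto-(P(\xi)+G(t))/P'(\xi)$ has Lipschitz constant at most $1/2$ on this disc. It sends $0$
to a number of absolute value $\rho/2$, so it maps the disc into itself. Its fixed point $t$ gives
the root $\alpha=\xi+t$.
\end{proof}

The third lemma is due to Po\"els \cite[Lemma 5.2]{Po25}. We recall its short proof.

\begin{lemma}\label{LemDim}
Let $P_1,\ldots,P_j$, with $2\le j\le N$, be linearly independent rational polynomials of degree at
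most $n$, and assume that $P_1$ and $P_2$ are coprime. For $h\ge n$, let $V_h$ be the span of those
polynomials $X^aP_i$, with $a\ge0$ and $1\le i\le j$, which have degree at most $h$. Then
$\dim V_{n+r}\ge2r+j$ for $0\le r\le N-j$.
\end{lemma}

\begin{proof}
For $h>n$ we have $V_{h+1}=V_h+XV_h$ and $XV_{h-1}\subset V_h\cap XV_h$. Therefore
$\dim V_{h+1}\le2\dim V_h-\dim V_{h-1}$, and the sequence of codimensions
$\gamma_h=h+1-\dim V_h$ is convex. It vanishes for $h\ge2n-1$, since $P_1$ and $P_2$ are coprime.
Hence it decreases strictly until it reaches $0$. As $\gamma_n\le N-j$, we get
$\gamma_{n+r}\le N-j-r$ for $0\le r\le N-j$.
\end{proof}

The proof below starts from an irreducible polynomial and a second polynomial of slightly smaller
height, which is coprime to it by Gelfond's Lemma. This device is classical; see
\cite[Section 4]{Po25} and, in the $p$-adic setting, \cite[Section 6]{BBS21} and \cite{Di26}.

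\begin{proof}[Proof of Theorem \ref{ThAll}]
Set $W=d\,(w_n^*(\xi)+1)$. We may assume that $W$ is finite, and we have to show that
$N\le(2-\log2)W$.

Let $\omega$ be the upper limit of $-\log\ell(P)/\log H(P)$, as $P$ runs through the primitive integer
polynomials of degree at most $n$ and $H(P)$ tends to infinity. By Lemma \ref{LemDir} (iii), we have
$\omega\ge N/d>1$. By \eqref{gelfond}, both $\ell$ and $H$ are multiplicative up to bounded factors.
So $\omega$ is also the upper limit along irreducible polynomials.

Let $P$ be primitive and irreducible. The resultant of $P$ and $P'$ is a non-zero integer of ordinary
absolute value $\ll H(P)^{2n-1}$. It can be written $AP+BP'$, where $A$ and $B$ are integer polynomials
of degree less than $n$ with $\|A\|_\infty,\|B\|_\infty\ll H(P)^{2n-2}$. Evaluating at $\xi$, we get
$m(P)\gg H(P)^{1-2n}$. If $\omega$ were infinite, Lemma \ref{LemNewton} would then show that $W$ is
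infinite. Hence $\omega$ is finite.

Let $P$ run through a sequence of irreducible polynomials whose height $H$ tends to infinity and for
which $\ell(P)=H^{-\omega+o(1)}$. By \eqref{gelfond}, there is $c_2$ in $(0,1)$ such that every
non-zero multiple of $P$ of degree at most $n$ has height greater than $c_2H$. Choose $q$ with
$\lambda_1(q)=c_2H$, and choose linearly independent $Q_1,\ldots,Q_N$ with $H_q(Q_k)=\lambda_k(q)$.
Since $H(Q_1)\le c_2H$, the polynomials $Q_1$ and $P$ are coprime. For every $\eps>0$, the definition
of $\omega$ gives, with a constant that also depends on $\eps$,
$$
e^q\le\frac{H}{H(Q_1)\,\ell(Q_1)}\ll H\cdot H(Q_1)^{\omega-1+\eps}\le H^{\omega+\eps}.
$$
Thus $e^q\le H^{\omega+o(1)}$ and $H_q(P)\le H^{1+o(1)}$.

Set $P_1=Q_1$ and $P_2=P$. For $k=3,\ldots,N$, choose $P_k$ among $Q_1,\ldots,Q_k$ outside the span of
$P_1,\ldots,P_{k-1}$. After passing to a subsequence, we may assume that $dq/\log H$ has a finite
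limit $s$. By Lemma \ref{LemMink}, we may also assume that $\log\lambda_k(q)/\log H$ has a finite limit
$a_k$ for $k=3,\ldots,N$. With $a_1=a_2=1$, the same lemma gives $a_1+\cdots+a_N\le s$. Increasing
$a_N$ if necessary, we arrive at
\begin{equation}\label{ak}
1=a_1=a_2\le a_3\le\cdots\le a_N,\qquad a_1+\cdots+a_N=s,\qquad H_q(P_k)\le H^{a_k+o(1)}.
\end{equation}
For $0\le k\le N$, set $B_k=2(N-k)+a_1+\cdots+a_k$. We claim that
\begin{equation}\label{key}
Wa_k\ge2s-B_k\qquad\hbox{whenever $2\le k\le N$ and $2B_k<3s$.}
\end{equation}

Fix such a $k$ and set $r=N-k$. We apply Lemma \ref{LemDim} successively with $j=2,\ldots,k$ to select
a basis $S_1,\ldots,S_{N+r}$ of the space of polynomials of degree at most $n+r$. The first $2r+2$
elements are monomial multiples of $P_1$ or $P_2$. For each $j=3,\ldots,k$, there is one further
element, which is a monomial multiple of one of $P_1,\ldots,P_j$. We take the $S_i$ to be primitive
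integer polynomials. By \eqref{ak},
\begin{equation}\label{prodS}
\prod_iH_q(S_i)\le H^{B_k+o(1)}.
\end{equation}
Set $g_i=H_q(S_i)/H(S_i)$ and $\mu=\max_i m(S_i)/g_i$. Note that $g_i\ge1$ and
$\ell(S_i)\le g_ie^{-q}$.

The determinant $\Delta$ of the coefficients of the $S_i$ is a non-zero integer with
$|\Delta|_\infty\ll\prod_i H(S_i)$. Whether $v$ is finite or not, this implies that
$$
|\Delta|\gg\prod_i\frac{\|S_i\|}{H(S_i)}.
$$
Since $n>2d$, the coordinates of $S(\xi)$ and $S'(\xi)$ are $2d$ independent linear forms in $S$. We
complete them to a system of coordinates and expand the determinant in this system. This gives
$$
|\Delta|\ll e^{-dq}\mu^d\prod_ig_i\|S_i\| .
$$
Comparing the two estimates and using \eqref{prodS}, we obtain $\mu^d\ge H^{s-B_k+o(1)}$. If $S$ is one
of the $S_i$ at which the maximum $\mu$ is attained, then
$$
\frac{\ell(S)}{m(S)}\le\frac{e^{-q}}{\mu}\le H^{-(2s-B_k)/d+o(1)},\qquad
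\frac{\ell(S)}{m(S)^2}\le\frac{e^{-q}}{\mu^2}\le H^{-(3s-2B_k)/d+o(1)}.
$$
Both quantities tend to $0$. By Lemma \ref{LemNewton}, the polynomial $S$ has a root $\alpha$ in $K$ with
$$
0<|\xi-\alpha|\le H^{-(2s-B_k)/d+o(1)}.
$$
For large $H$ this root is non-zero, so it is a root of one of $P_1,\ldots,P_k$. It therefore has degree
at most $n$ and height at most $H^{a_k+o(1)}$. This proves \eqref{key}.

It remains to combine these inequalities. Set $u(j)=B_{N-j}-s$ for $j=0,\ldots,N$, and extend $u$ to
$[0,N]$ by linear interpolation. Then
$$
u(0)=0,\qquad u(N)=2N-s,\qquad u(j+1)-u(j)=2-a_{N-j}\le1 .
$$
By \eqref{key}, for every $j$ with $0\le j\le N-2$ and $u(j)<s/2$, we have
\begin{equation}\label{key2}
Wa_{N-j}\ge s-u(j).
\end{equation}
Taking $j=0$, we see that $W>0$. If $s>2W$, an induction on $j$ gives $u(j)\le0$ and $a_{N-j}>2$ for
$0\le j\le N-2$, contrary to $a_2=1$. Hence $t:=2W-s$ is non-negative. It follows that \eqref{key2} also
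holds when $u(j)\ge s/2$, because then $Wa_{N-j}\ge W\ge s/2\ge s-u(j)$. Consequently,
$$
u(j+1)-u(j)\le\frac{t+u(j)}{W},\qquad0\le j\le N-2 .
$$
By induction and the inequality $1+y\le e^y$, we deduce that $t+u(x)\le te^{x/W}$ for $0\le x\le N-1$.

If $W\log2\le N-1$, this gives $u(W\log2)\le t$. Since the slopes of $u$ are at most $1$, we get
$$
2N-s=u(N)\le t+N-W\log2=(2-\log2)W+N-s,
$$
which is the required inequality. If $W\log2>N-1$, then $W>N$ because $N\ge4$, and the inequality holds
as well.
\end{proof}

\end{document}
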